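\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem 1 (preliminary version: no particles)}
\newtheorem*{thmB}{Theorem 1}
\newtheorem*{thmC}{Theorem 2}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\renewcommand{\thesubsection}{\arabic{section}.\alph{subsection}}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\cA}{\mathcal A}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
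\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

\title[The gauge group of a commuting projector model]{Topological order in three dimensions:\\ the gauge group of a commuting projector model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Commuting projector Hamiltonians are the standard solvable models of topological order. Given a translation invariant one on $\ZZ^3$, whose ground state is locally unique on every topological ball, we construct a finite group $G$. We prove that, after adding ancillas, a finite depth circuit turns the ground state into the gauging of an invertible $G$-symmetric state. This establishes, for such models, the prediction of Lan, Kong and Wen that topological order in three space dimensions is always finite gauge theory. The proof rests on a factorization formula for spaces of excited states, and on a way of cutting solid tori which shows that a model without point particles is invertible.
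\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Topological order and gauge theory}
A gapped lattice system has \emph{topological order} if it supports excitations that local operators cannot create. In two space dimensions these are anyons, and there is a great variety of them. In three dimensions there are particles and flux loops, and the basic examples are gauge theories with a finite gauge group \cite{DW}. Such a theory is obtained by starting from a symmetric state without topological excitations, and \emph{gauging} its symmetry \cite{LG,HVSCV}.

\subsection*{The expected classification}
Lan, Kong and Wen \cite{LKW,LW} predicted that, apart from non-liquid phases such as fracton models \cite{Haah}, there is nothing else. Their argument has three steps. The particles should form a symmetric tensor category, and hence be the representations of a finite group. It should be possible to condense all of them. Finally, every flux loop should be detectable by some particle, so that nothing survives the condensation. The last step is a physical postulate, called remote detectability.

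\subsection*{Earlier work}
Johnson-Freyd \cite{JF} made this argument into a theorem about higher categories. There, the category of excitations and remote detectability are part of the definition of a topological order. The problem of deriving them from a Hamiltonian, and of drawing a conclusion about its ground state, is left aside.

Most rigorous work on that problem concerns two dimensions. The sector theory of Doplicher, Haag and Roberts \cite{DHR} was adapted to spin systems in \cite{Na,Og,Bh}, and the Haag duality that it needs is proved for large classes of models in \cite{OPR,NPW,KO}. Kim and Ranard \cite{KR} map states that obey the entropic axioms of \cite{SKK}, and that have a gapped boundary, to string-net states. In three dimensions, Shi, Huang and McGreevy \cite{SHM} derive a nondegenerate pairing between particles and flux loops from entropic axioms. Pauli stabilizer models are analysed in \cite{DKCW,RY}. We know of no earlier result that exhibits the ground state of a general class of three-dimensional Hamiltonians as a gauge theory.

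\subsection*{Topological models}
Put a copy of $\CC^d$, $d\ge2$, at each site of $\ZZ^3$. For $X\subset\RR^3$, let $\fA(X)$ be the $C^*$-algebra of the sites in $X$, and let $\fA=\fA(\RR^3)$. Distances are measured in the supremum norm, and $X^{+t}$ is the closed $t$-neighbourhood of $X$.

A \emph{model} is a translation invariant family of commuting projections $P_x\in\fA(\{x\}^{+\ell})$, for $x\in\ZZ^3$ and some integer $\ell\ge 1$, such that some state $\omega$ has $\omega(P_x)=1$ for all $x$. Periodic families reduce to this case by regrouping sites. A state, or a vector in a representation, \emph{satisfies} a set $T$ if $P_x=1$ on it for all $x\in T$. We say that $T$ \emph{determines} $X$ if all the states that satisfy $T$ agree on $\fA(X)$.

\begin{definition*}
A model is \emph{topological} if $B^{+\ell}$ determines $X$ whenever $B$ is a piecewise linear $3$-ball that contains $X^{+\ell}$.
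\end{definition*}

This is the local topological order condition of \cite{BHM}, imposed on balls of all shapes. It holds for lattice gauge theory, because flat connections on a ball are gauge trivial. Some such condition is needed to exclude fracton models, which have infinitely many types of particles.

In a topological model the ground state $\omega$ is unique. A \emph{particle} is an irreducible representation of $\fA$, up to equivalence, in which some nonzero vector satisfies the complement of a bounded set.

Two states are \emph{equivalent} if, after adding ancillas of bounded dimension in product states, they are related by a finite depth circuit of bounded range. A state $\nu$ is \emph{invertible} if $\nu\otimes\chi$ is equivalent to a product state for some state $\chi$. The simplest case of our result is remote detectability:

\begin{thmA}
If the vacuum is the only particle of a topological model, then its ground state is invertible.
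\end{thmA}

\subsection*{The gauge group}
Let $G$ be a finite group, and let $z$ be a central element with $z^2=1$. We write $\Rep(G,z)$ for the category of representations of $G$, with the symmetry of super vector spaces graded by $z$.

Divide $\RR^3$ into cubes of side $L$. A \emph{$(G,z)$-system} consists of spins on which $G$ acts trivially, together with a finite dimensional representation $R_v$ of $G$ in each cube $v$. Vectors that are odd under $z$ are fermionic. If $z\ne1$, tensor products are graded, gates are even, and ancillas may be fermionic.

To gauge a $G$-invariant state $\nu$, attach $\ell^2(G)$ to each pair $(v,w)$ of adjacent cubes, ordered along the coordinate axes. Let $\delta$ be the product state in which all these variables equal $1\in G$. The gauge transformation $h$ at $v$ acts by $R_v(h)$, by $y\mapsto hy$ on the pairs $(v,w)$, and by $y\mapsto yh^{-1}$ on the pairs $(u,v)$. Let $\Pi_B$ be the projection onto the vectors fixed by all gauge transformations in a box $B$. The \emph{gauging} of $\nu$ is the state
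\[
\nu^G(a)=\lim_{B\nearrow\RR^3}\frac{(\nu\otimes\delta)(\Pi_B\,a\,\Pi_B)}{(\nu\otimes\delta)(\Pi_B)}.
\]

\begin{thmB}
Let $\omega$ be the ground state of a topological model on $\ZZ^3$. There are finitely many particles, and they generate a symmetric tensor category $\Rep(G,z)$ with $G$ finite.

Moreover, there is an invertible $G$-invariant state $\nu$ of a $(G,z)$-system such that $\omega$ is equivalent to $\nu^G$. The state $\nu$ is the unique frustration-free ground state of a finite range commuting projector Hamiltonian.
\end{thmB}

\begin{remark*}
The theorem reduces the classification of topological models to that of invertible states with finite symmetry. We do not classify the latter, so we do not identify $\nu$ with a group cohomology state. We also make no claim about Hamiltonians whose terms do not commute, and $\nu$ is not asserted to be periodic.
\end{remark*}

\subsection*{Factorization along walls and along discs}
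Parts of our method resemble the construction of conformal blocks by Bartels, Douglas and Henriques \cite{BDH}. They assign a vacuum sector to each cell of a surface and glue these together. They show that the result factorizes when the surface is cut along intervals, and not only along circles. From that finer factorization they deduce that no nontrivial sector is invisible to the braiding. We work on the lattice, with a finite dimensional filling operation (Lemma \ref{fill}) in place of Connes fusion. None of their theorems is used.

For a bounded set $S$, let $V(S)$ be the space of vectors, of all charges, that are excited only in $S$. It is a finite dimensional representation of $G$. The gluing formula reads as follows (see Main Theorem \ref{main} for the precise statement).

\begin{thmC}
For boxes $S_1,\dots,S_n$ in a coarse grid, separated by walls, there is a $G$-equivariant unitary
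\[
V(S_1)\otimes\dots\otimes V(S_n)\cong V(S_1\cup\dots\cup S_n).
\]
The $G$-invariant operators on neighbouring factors are implemented by local operators.
\end{thmC}

This lets us write down the condensate $\nu$. To prove that $\nu$ is invertible, we assemble it one cell at a time. The two-dimensional cells are attached along solid tori, which could carry flux. Cutting a solid torus along discs (Lemma \ref{ring}) shows that there is no flux once there are no particles. This step plays the part of the modularity argument of \cite{BDH}.

\section{Particles}

Fix a topological model. A \emph{box} is a product of three compact intervals, and $B^{-t}$ is the box $B$ shrunk by $t$. A \emph{column} is a set $R\times[h,\infty)$, where the rectangle $R$ is called its \emph{shadow}. A set has \emph{mesh} $m$ if it is a union of cubes of the grid with vertices $m\ZZ^3$.

We call $P_x$ a \emph{term}. It lies in $T$ if $x\in T$, and it \emph{touches} $C$ if $\{x\}^{+\ell}$ meets $C$. The product of the terms in $T$ is denoted $P_T$. For unbounded $T$ this is a strong limit. Thus $T$ determines $X$ exactly when $P_TaP_T=\omega(a)P_T$ for all $a\in\fA(X)$, in every representation.

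The states that satisfy all terms form a face of the state space, so $\omega$ is pure. Let $(H,\Omega)$ be its GNS representation. If $B$ is a box, then $B^{+2\ell}$ determines $B$. Therefore
\begin{equation}\label{cluster}
\omega(ab)=\omega(a)\omega(b)\quad\text{for $a\in\fA(B)$ and $b$ supported outside $B^{+3\ell}$.}
\end{equation}
A box with a notch in its top face is a ball. So, for a column $\Lambda$,
\begin{equation}\label{cup}
S^c\text{ determines }\Lambda^c\quad\text{whenever } S^{+3\ell}\subset\Lambda.
\end{equation}

\subsection{Moving excitations}
Our first lemma is an algebraic relative of the merging operation of \cite{SKK}. It uses neither translation invariance nor the topological condition.

\begin{lemma}\label{fill}
Let $C$ be any set and let $T$ be bounded. There are finitely many operators $k_i\in\fA(T^{+\ell})$ such that $P_Tk_i=k_i$, each $k_i$ commutes with the terms that do not touch $C$, and $\pi=\sum k_i^*k_i$ is a projection in $\fA(T^{+\ell}\setminus C)$ with $\omega(\pi)=1$.
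\end{lemma}

\begin{proof}
Let $e_{ij}$ be matrix units for $\fA(C\cap T^{+\ell})$. The operator $h=\sum e_{ji}P_Te_{ij}$ commutes with them, so it lies in $\fA(T^{+\ell}\setminus C)$. It also commutes with the terms that do not touch $C$. Let $\p i$ be its support projection. Then $P_Te_{ij}(1-\pi)=0$ for all $i,j$, so $\pi\ge P_T$ and $\omega(\pi)=1$. Take the operators $P_Te_{ij}h^{-1/2}$, with the inverse formed on the support of $h$.
\end{proof}

Suppose that a state $\varphi$ satisfies a set which determines $T^{+\ell}\setminus C$. Then $\varphi(\pi)=1$, and $\sum\varphi(k_i^*\,\cdot\,k_i)$ is a state. It satisfies $T$, it still satisfies those terms of $\varphi$ that do not touch $C$, and it agrees with $\varphi$ outside $T^{+\ell}$. We call this operation \emph{filling}.

Put $m=100\ell$. A \emph{spot} is a cube of radius $10\ell$ centred at a site.

\begin{lemma}\label{move}
\textup{(a)} Let $B$ be a ball of mesh $m$, and let $Y$ be the spot at the centre of one of its boundary squares. There are $k_i\in\fA(B^{+2\ell})$ with the following property. If a vector $\xi$ satisfies $(\partial B)^{+4\ell}$, then $\xi=\sum k_i^*k_i\xi$, and $k_i\xi$ satisfies $B^{+\ell}\setminus Y$ along with all the terms outside $B^{+\ell}$ that $\xi$ satisfies.

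\textup{(b)} Let $\Lambda$ be a column of mesh $m$, and let $\varphi$ satisfy $(\partial\Lambda)^{+4\ell}$ and all but finitely many terms in $\Lambda$. Then some state agrees with $\varphi$ outside $\Lambda^{+2\ell}$, and satisfies $\Lambda$ along with all the terms that $\varphi$ satisfies.

\textup{(c)} Let $B$ be a box of mesh $m$, and let $\varphi$ satisfy $(\partial B)^{+2m}$. Then some state agrees with $\varphi$ on $B^{-2m}$, and satisfies $B^c$ along with all the terms that $\varphi$ satisfies.
\end{lemma}

\begin{proof}
(a) Apply Lemma \ref{fill} with $C=B$ and $T=B^{+\ell}\setminus Y$. Let $D$ be the disc formed by the points of $\partial B$ at distance at least $7\ell$ from the centre of $Y$. Then $T^{+\ell}\setminus C\subset D^{+2\ell}$. The set $D^{+3\ell}$ is a regular neighbourhood of a disc, hence a ball. So $(\partial B)^{+4\ell}$ determines $T^{+\ell}\setminus C$.

(b) Truncate $\Lambda$ at height $nm$, fill as in (a) with $Y$ on the top face, and take a weak$^*$ limit point as $n\to\infty$.

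(c) Choose $Y$ on the top face of $B$, and let $C$ be the closure of $B^c$. Fill with $T$ the part of $C^{+\ell}\setminus Y$ within distance $n$ of $B$. This is allowed, because again $T^{+\ell}\setminus C\subset D^{+2\ell}$. A limit point as $n\to\infty$ has the required properties, except for the terms in $Y$. Now apply (b) to the column over the boundary square at $Y$, starting $m$ below the top of $B$.
\end{proof}

\subsection{Finiteness}
For a representation $\rho$, let $W_\rho(S)$ be the space of vectors that satisfy $S^c$. In a particle, the union of these spaces over bounded $S$ is invariant under local operators, hence dense.

\begin{proposition}\label{finite}
Let $S$ be bounded. The sum $\bigoplus_\rho W_\rho(S)$ over all particles is finite dimensional. Every state that satisfies $S^c$ is a finite mixture of vector states from the spaces $W_\rho(S)$. Every element of $\bigoplus_\rho\End W_\rho(S)$ is the restriction of a local operator.
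\end{proposition}

\begin{proof}
We use the cleaning argument from the theory of quantum codes \cite{BPT}. Choose a column $\Lambda\supset S^{+3\ell}$. Let $B_n$ be its part between heights $h$ and $n$, where $h$ is fixed so that $B_n^{+2\ell}$ misses $S$. Put $P=P_{B_n^{+2\ell}}$. Choose $a_0=1,a_1,\dots\in\fA(B_n)$ so that the $a_i\Omega$ form an orthonormal basis of $\fA(B_n)\Omega$, and put $v_i=a_iP$. Then $v_i^*v_j=\delta_{ij}P$, and $cv_j=\sum_i\omega(a_i^*ca_j)v_i$ for $c\in\fA(B_n)$. Consequently
\[
\kappa_n(a)=\sum v_i\,a\,v_i^*
\]
commutes with $\fA(B_n)$, and we have $\kappa_n(1)\le1$ and $P\kappa_n(a)P=PaP$.

Let $E_n$ be the normalized partial trace over the sites of $\Lambda\setminus B_n$ of height at most $n+3\ell$. Their number does not depend on $n$, so $y\le C\,E_n(y)$ for $y\ge0$, with a fixed constant $C$. If $a$ is local and $n$ is large, then $E_n\kappa_n(a)\in\fA(\Lambda^c)$. For $a\ge0$ and any state $\varphi$ that satisfies $S^c$, \eqref{cup} gives
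\[
\varphi(a)=\varphi(\kappa_n(a))\le C\,\omega(E_n\kappa_n(a)).
\]
So all such states are dominated by $C\mu$, where $\mu$ is a limit point of the functionals $\omega E_n\kappa_n$.

These states are the normal states of $p\fA^{**}p$, where $p=P_{S^c}$. Hence $\mu\ge 1/C$ on every nonzero projection of that algebra, which is therefore finite dimensional. It follows that $p\fA^{**}p=\bigoplus_\rho\End W_\rho(S)$, and that each of its elements has the form $pap$ with $a$ local. Finally, replace $a$ by $P_TaP_T$, where $T$ consists of the terms outside $S$ that touch the support of $a$. The new operator commutes with all terms outside $S$, and restricts to $pap$.
\end{proof}

\begin{corollary}\label{local}
There are finitely many particles, and $W_\rho(Y)\ne0$ for every particle $\rho$ and spot $Y$.

Moreover, there is a multiple $s\ge3m$ of $m$ with the following property. If $B$ is a ball of mesh $s$ and $S\subset B$, then every element of $\bigoplus_\rho\End W_\rho(S)$ is the restriction of an operator in $\fA(B^{+s})$ that commutes with all terms outside $S$.
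\end{corollary}

\begin{proof}
By translation invariance, the number of particles with $W_\rho(Y)\neq0$ is the same for all spots. By Lemma \ref{move}(a), applied to a large box, any finite set of particles occurs at a common spot. This proves the first claim.

By Proposition \ref{finite} and translation invariance, there is an $r$ such that $\bigoplus\End W_\rho(Y)$ is implemented by $\fA(Y^{+r})$ for every spot $Y$. Take $s\ge3m+r$, and apply Lemma \ref{move}(a) to the ball $B^{+m}$. The operators $k_i$ map each $W_\rho(S)$ to $W_\rho(Y)$. Given $\xi,\xi'\in W_\rho(S)$, let $x_{ij}\in\fA(Y^{+r})$ implement $|k_i\xi'\rangle\langle k_j\xi|$. Then $\sum k_i^*x_{ij}k_j$ implements $|\xi'\rangle\langle\xi|$. Compress it as at the end of the previous proof.
\end{proof}

\subsection{The algebra associated to a column}
From now on, columns have mesh $s$, and we abbreviate $\Lambda_k=\Lambda^{+ks}$. Define von Neumann algebras on $H$ by
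\[
\cA(X)=\fA(X)'',\qquad \cA^d(X)=\fA(X^c)'.
\]
They are factors, because $\fA(X)$ and $\fA(X^c)$ commute and together act irreducibly.

\begin{proposition}\label{haag}
For a column $\Lambda$, the factor $\cA(\Lambda)$ is infinite, $\cA^d(\Lambda)\subset\cA(\Lambda_8)$, and
\begin{equation}\label{dualLTO}
P_{\Lambda_5}\,x\,P_{\Lambda_5}=\omega(x)P_{\Lambda_5}\qquad\text{for }x\in\cA^d(\Lambda).
\end{equation}
\end{proposition}

\begin{proof}
A cube of radius $2\ell$ determines its centre, so the product of its terms is not $1$. The nonzero projection $P_{\Lambda^{-\ell}}\in\cA(\Lambda)$ lies below infinitely many disjoint translates of such a product. A normal tracial state would vanish on it. So $\cA(\Lambda)$ is infinite.

Let $X$ be a column or the closure of the complement of one. It is an increasing union of balls of mesh $s$. If $\rho$ is a particle and $0\ne\xi\in W_\rho(S)$ for a bounded $S\subset X$, then Corollary \ref{local} gives
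\begin{equation}\label{create}
W_\rho(X)\subset\overline{\rho(\fA(X^{+s}))\xi}.
\end{equation}

Let $x\in\cA^d(\Lambda)$. The vector $x\Omega$ satisfies $\Lambda_1^c$, so $x\Omega=\lim a_n\Omega$ with $a_n\in\fA(\Lambda_2)$. By \eqref{cluster}, $\omega(bx)=\omega(b)\omega(x)$ for $b\in\fA(\Lambda_3^c)$. By \eqref{create}, $P_{\Lambda_5}H\subset\overline{\fA(\Lambda_3^c)\Omega}$. These two facts give \eqref{dualLTO}.

Apply \eqref{dualLTO} to the column $\Lambda_2$, and put $P=P_{\Lambda_7}$. We get $\|(x-a_n)P\|=\|(x-a_n)\Omega\|\to0$, so $xP\in\cA(\Lambda_8)$. For $c\in\fA(\Lambda)$ and $c'\in\fA(\Lambda_8\setminus\Lambda)$, it follows that
\[
xcc'P=c'(xc)P\in\cA(\Lambda_8).
\]
Thus $x$ multiplies the ideal of $\cA(\Lambda_8)$ generated by $P$ into $\cA(\Lambda_8)$. That ideal is weakly dense, so $x\in\cA(\Lambda_8)$.
\end{proof}

\subsection{The category of particles}
Any two columns lie in a third, so the norm closure $\fB$ of $\bigcup_\Lambda\cA(\Lambda)$ is a $C^*$-algebra. Call $\Lambda$ and $\Lambda'$ \emph{far apart} if $\Lambda_{10}$ and $\Lambda'_{10}$ have disjoint shadows.

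Let $\rho$ be a particle and $\Lambda$ a column. By Corollary \ref{local} and \eqref{cup}, some vector of $\rho$ induces $\omega$ on $\fA(\Lambda^c)$. The restrictions of $\rho$ and of the vacuum representation to $\fA(\Lambda^c)$ are factorial, so they are quasi-equivalent. As $\Lambda$ is arbitrary, $\rho$ is normal on the algebra of every column. The commutants of both restrictions therefore contain a copy of $\cA(\Lambda)$ and are infinite, so the restrictions are unitarily equivalent.

Thus every finite direct sum of particles is equivalent to a representation on $H$ that is \emph{localized} in $\Lambda$, meaning that it is the identity on $\fA(\Lambda^c)$. For $\Lambda'\supset\Lambda$, its normal extension maps $\cA(\Lambda')$ into $\cA^d(\Lambda')$. By Proposition \ref{haag}, we obtain an endomorphism of $\fB$. Let $\Delta$ be the set of these endomorphisms. Their intertwiners lie in $\fB$, by the same proposition.

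\begin{proposition}\label{cat}
Under composition, $\Delta$ is a symmetric tensor $C^*$-category with simple unit, direct sums, subobjects and conjugates. The symmetry $\varepsilon(\rho,\sigma)$ equals $1$ when $\rho$ and $\sigma$ are localized far apart.
\end{proposition}

\begin{proof}
\emph{Products.} It suffices to consider particles $\rho,\sigma$ localized in columns $\Lambda,\Lambda'$ that are far apart. Pick spots with $Y^{+3\ell}\subset\Lambda$ and $Y'^{+3\ell}\subset\Lambda'$. A unit vector of $W_\rho(Y)$ induces $\omega$ on $\fA(\Lambda^c)$, so it has the form $x\Omega$ with $x\in\cA^d(\Lambda)$. Choose $x'\Omega\in W_\sigma(Y')$ similarly.

If a term $P_t$ does not touch $\Lambda'$, then $\rho\sigma(P_t)=\rho(P_t)$ commutes with $x'$. The same holds with the roles exchanged. Hence $\zeta=xx'\Omega$ lies in $W_{\rho\sigma}(Y\cup Y')$. For $c\in\fA(\Lambda_2)$ and $c'\in\fA(\Lambda_2')$,
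\[
\rho\sigma(cc')\zeta=\big(\rho(c)x\big)\big(\sigma(c')x'\big)\Omega,
\]
and the two brackets commute. By \eqref{create}, applied to each bracket in turn, these vectors approximate $aa'\Omega$ for any $a\in\fA(\Lambda)$ and $a'\in\fA(\Lambda')$. Since $\rho\sigma$ is the identity outside $\Lambda\cup\Lambda'$, the vector $\zeta$ is cyclic. By Proposition \ref{finite}, $\rho\sigma$ is a finite direct sum of particles.

\emph{Symmetry.} Following \cite{DHR}, choose unitaries $u:\rho\to\rho'$ and $v:\sigma\to\sigma'$ with $\rho',\sigma'$ localized far apart, and put $\varepsilon(\rho,\sigma)=\sigma(u^*)v^*u\rho(v)$. This is unchanged when one localization is moved within a column far apart from the other, since the other endomorphism then fixes the transporter. Shadows are rectangles in a plane, so any two choices are related by a chain of such moves. Hence $\varepsilon$ is well defined, natural and multiplicative, and $\varepsilon(\sigma,\rho)\varepsilon(\rho,\sigma)=1$.

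\emph{Conjugates.} Let $\rho$ be a particle localized in $\Lambda$. Let $Y_n$ be the translate of a fixed spot by $(ns,0,0)$, and pick unit vectors $\xi_n\in W_\rho(Y_n)$. Corollary \ref{local} provides operators $t_n$, supported within bounded distance of $Y_n$, with $\rho(t_n)\xi_n=\xi_{n+1}$ and $\rho(t_n^*)\xi_{n+1}=\xi_n$. For a given column $\Lambda'$ and large $n$, the operator $\rho(t_n)=t_n$ commutes with $\cA(\Lambda')$. So the states $\langle\xi_n,\cdot\,\xi_n\rangle$ are eventually constant on $\cA(\Lambda')$. Their limit $\psi$ is a state on $\fB$ that is normal on each column.

The state $\psi\circ\rho$ satisfies all terms, so it equals $\omega$. The state $\psi$ satisfies the complement of $\Lambda^{+\ell}$, and by normality $\psi(P_{\Lambda^{+\ell}\setminus B})\to1$ as the box $B$ grows. In the GNS representation of $\psi|_\fA$, the cyclic vector is thus a limit of vectors that satisfy the complement of a box. By Proposition \ref{finite}, that representation is a direct sum of particles $\sigma_k\in\Delta$. The corresponding decomposition of $\psi$ holds on $\fB$, by normality. As $\omega$ is pure, some vector of $\sigma_1\rho$ induces $\omega$. So, with $\sigma=\sigma_1$, there is an isometric intertwiner $R:\mathrm{id}\to\sigma\rho$.

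The map $\phi=R^*\sigma(\cdot)R$ is a left inverse of $\rho$, and $\lambda=\phi(\varepsilon(\rho,\rho))\in\End(\rho)$ is a real number, the statistics parameter of \cite{DHR}. Suppose that $\lambda=0$. A permutation operator in $\End(\rho^n)$ that moves the first factor has the form $\rho(a)\varepsilon(\rho,\rho)\rho(b)$, and is killed by $\phi$. So $\phi^n$ kills all permutations except the identity, and the $n!$ permutation operators are linearly independent. But there are finitely many particles, with finite fusion multiplicities, so $\dim\End(\rho^n)$ grows at most exponentially. Hence $\lambda\ne0$.

Put $\bar R=\varepsilon(\sigma,\rho)R$. Naturality gives $\varepsilon(\rho,\sigma)\rho(R)=\sigma(\varepsilon(\rho,\rho))R$, so $\bar R^*\rho(R)=\lambda$. The scalar $R^*\sigma(\bar R)\in\End(\sigma)$ equals
\[
R^*R^*\sigma(\bar R)R=R^*\sigma\big(\rho(R^*)\bar R\big)R=\lambda .
\]
Thus $R$ and $\lambda^{-1}\bar R$ solve the conjugate equations.
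\end{proof}

\section{The Hilbert space associated to a union of boxes}

\subsection{Charged fields}
The algebra $\fB$ has trivial centre. By Proposition \ref{cat}, the duality theorem and crossed product construction of Doplicher and Roberts \cite{DR1,DR2} apply to $\Delta$. They provide a compact group $G$, a central element $z$ with $z^2=1$, and a $C^*$-algebra $\fF$ with an action of $G$, such that:
\begin{itemize}
\item $\fF^G=\fB$;
\item for $\rho\in\Delta$, the space $K_\rho=\{\psi\in\fF:\psi b=\rho(b)\psi\ \ \forall b\in\fB\}$ has a finite basis with $\psi_i^*\psi_j=\delta_{ij}$ and $\sum\psi_i\psi_i^*=1$, and the spaces $\fB K_\rho$ span a dense subspace of $\fF$;
\item $\rho\mapsto K_\rho$ is an equivalence $\Delta\simeq\Rep(G,z)$, and $\varepsilon(\rho,\sigma)\psi\psi'=\pm\psi'\psi$ for homogeneous $\psi\in K_\rho$, $\psi'\in K_\sigma$, the sign being negative when both are odd.
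\end{itemize}
There are finitely many particles, so $G$ is finite and $\fF=\bigoplus_\rho\fB K_\rho$. This proves the first part of Theorem 1.

Let $E_G:\fF\to\fB$ be the average over $G$. Let $\hat H\supset H$ be the GNS space of $\omega\circ E_G$, and $U$ the representation of $G$ on it. The subspace spanned by $K_\rho^*H$ is the tensor product of $\overline{K_\rho}$ with the representation $\rho$ of $\fA$. For bounded $S$ we define
\[
V(S)=P_{S^c}\hat H\cong\bigoplus_\rho\overline{K_\rho}\otimes W_\rho(S).
\]
Then $V(\emptyset)=\CC\Omega$, and the $G$-invariant operators on $V(S)$ form the algebra $\bigoplus\End W_\rho(S)$. Put $\fF(\Lambda)=\fF\cap\fA(\Lambda^c)'$.

\begin{lemma}\label{fields}
\textup{(a)} If $\Lambda$ and $\Lambda'$ are far apart, then $\fF(\Lambda)$ and $\fF(\Lambda')$ commute in the graded sense.

\textup{(b)} The commutant of $\fA(\Lambda^c)$ on $\hat H$ is spanned by $\fF(\Lambda)U(G)$.

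\textup{(c)} For $f\in\fF(\Lambda)$ we have $P_{\Lambda_6}fP_{\Lambda_6}=\langle\Omega,f\Omega\rangle P_{\Lambda_6}$. In particular, $f\Omega=0$ implies $fP_{\Lambda_6}=0$.
\end{lemma}

\begin{proof}
Choose representatives $\rho$ of the particles localized in $\Lambda$. Then $K_\rho\subset\fF(\Lambda)$. The coefficients of $f\in\fF(\Lambda)$ are multiples of $E_G(f\psi_i^*)\in\cA^d(\Lambda)$, so $\fF(\Lambda)=\bigoplus\cA^d(\Lambda)K_\rho$. Now (a) follows from Propositions \ref{haag} and \ref{cat}.

The operators $\psi_i^*$ identify $\hat H$, as an $\fA(\Lambda^c)$-module, with a finite sum of copies of $H$. The commutant is therefore spanned by the operators $\psi^*be\psi'$, where $b\in\cA^d(\Lambda)$ and $e=|G|^{-1}\sum U(g)$ is the projection onto $H$. This gives (b).

If $f\Omega=0$, then \eqref{dualLTO} gives $E_G(P_{\Lambda_5}f^*fP_{\Lambda_5})=0$, so $fP_{\Lambda_5}=0$. For general $f$, the vector $P_{\Lambda^{+\ell}}f\Omega$ satisfies all terms, so it equals $\langle\Omega,f\Omega\rangle\Omega$. Apply the special case to $P_{\Lambda^{+\ell}}f-\langle\Omega,f\Omega\rangle\in\fF(\Lambda_1)$ to get (c).
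\end{proof}

\subsection{Factorization along walls}
Put $L=100s$. The \emph{core} of a box $B$ of mesh $L$ is $B^\circ=B^{-L/4}$.

\begin{maintheorem}\label{main}
Let $B_1,\dots,B_n$ be boxes of mesh $L$ with disjoint interiors. There is a $G$-equivariant unitary
\[
J:V(B_1^\circ)\otimes\dots\otimes V(B_n^\circ)\longrightarrow V(B_1^\circ\cup\dots\cup B_n^\circ),
\]
where the tensor product is graded. It is compatible with permuting the boxes, with omitting factors $\Omega$, and with grouping boxes whose union is a box.

Suppose that $B=B_1\cup\dots\cup B_j$ is a box, and let $x$ be a $G$-invariant operator on the first $j$ factors. Then there is an $\hat x\in\fA((B^\circ)^{+s})$, independent of the remaining boxes, that commutes with all terms outside $B_1^\circ\cup\dots\cup B_j^\circ$ and satisfies $\hat xJ=J(x\otimes1)$.
\end{maintheorem}

\begin{proof}
For a box $B$ of mesh $L$, let $\vec B$ and $\Lambda=\Lambda(B)$ be the columns obtained by extending $B$ and $B^\circ$ upwards. Then $\Lambda_{24}$ lies in the interior of $\vec B$. Let $S$ be a bounded set that misses that interior. We first split off the single factor $V(B^\circ)$ from $V(B^\circ\cup S)$.

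Let $\eta\in V(B^\circ\cup S)$. By Lemma \ref{move}(b) for $\Lambda_1$, its vector state agrees outside $\Lambda_2$ with a state that satisfies $S^c$. By Proposition \ref{finite}, the latter is a finite mixture of vectors of $V(S)$. By uniqueness of the GNS representation, $\eta$ is a sum of images of those vectors under operators that commute with $\fA(\Lambda_2^c)$. Lemma \ref{fields}(b) now gives
\[
\eta=\sum f_i\eta_i,\qquad f_i\in\fF(\Lambda_2),\quad\eta_i\in V(S).
\]
Multiply on the left by the product of the terms in $\Lambda_2^{+\ell}\setminus B^\circ$, which fixes $\eta$. We may thus assume instead that $f_i\in\fF(\Lambda_3)$ and $f_i\Omega\in V(B^\circ)$.

Taking $S=\emptyset$, we see that each $\xi\in V(B^\circ)$ equals $c(\xi)\Omega$ for some $c(\xi)\in\fF(\Lambda_3)$, which we choose homogeneous if $\xi$ is. Vectors of $V(S)$ satisfy $\Lambda_{24}$. So by Lemma \ref{fields}(c), the restriction of $c(\xi)$ to $V(S)$ depends only on $\xi$, and
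\begin{equation}\label{inner}
\langle c(\xi)\eta,c(\xi')\eta'\rangle=\langle\xi,\xi'\rangle\langle\eta,\eta'\rangle
\qquad\text{for all $\eta,\eta'$ that satisfy $\Lambda_9$.}
\end{equation}
A term $P_t$ that does not touch $\Lambda_3$ commutes with $c(\xi)$. If $P_t$ touches $\Lambda_3$ and $t\notin B^\circ$, then $(1-P_t)c(\xi)\in\fF(\Lambda_4)$ kills $\Omega$, hence kills $V(S)$. Altogether, $\xi\otimes\eta\mapsto c(\xi)\eta$ is an equivariant unitary $V(B^\circ)\otimes V(S)\to V(B^\circ\cup S)$.

Call an ordering of the boxes \emph{admissible} if $\vec B_i$ misses the interior of $B_k$ whenever $i<k$. Ordering by decreasing height of the bottom face is admissible. For an admissible ordering, set
\[
J(\xi_1\otimes\dots\otimes\xi_n)=c(\xi_1)\cdots c(\xi_n)\Omega .
\]
This is an equivariant unitary, by induction. If the shadows of two boxes have overlapping interiors, then the upper box must come first. So any two admissible orderings differ by a sequence of transpositions of consecutive boxes whose shadows have disjoint interiors. By Lemma \ref{fields}(a), $J$ is independent of the ordering. Factors $\Omega$ can be omitted, since we may take $c(\Omega)=1$.

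Now let $B=B_1\cup\dots\cup B_j$. Order $B,B_{j+1},\dots,B_n$ admissibly, and then replace $B$ by its constituents, themselves in admissible order. The result is admissible. The fields of the constituents are consecutive, and their product lies in $\fF(\Lambda(B)_3)$. It is therefore a valid choice of $c(\xi)$ for $\xi=J(\xi_1\otimes\dots\otimes\xi_j)\in V(B^\circ)$. This is compatibility with grouping.

Finally, let $\hat x$ implement $JxJ^*$, as in Corollary \ref{local} for the ball $B^\circ$. It commutes with the fields of the boxes that precede $B$, since their columns miss the interior of $B$. Moreover, $\hat x\,c(\xi)$ is a valid choice of $c(\hat x\xi)$. Hence $\hat xJ=J(x\otimes1)$.
\end{proof}

\section{Invertibility}\label{sec:inv}

In this section only, $(P_x)$ is any family of commuting even projections of range $\ell$ with a common even ground state $\omega$. The sites have bounded dimension and may be fermionic, and we do not assume translation invariance. Lemma \ref{fill} holds with the same proof: for homogeneous matrix units, $h$ is even and the $k_i$ are homogeneous.

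A \emph{shell} is a set $B\setminus\operatorname{int}Z$ for boxes $Z\subset B$. A \emph{ring} is a set $(R\setminus\operatorname{int}R')\times I$, up to a permutation of coordinates, for rectangles $R'\subset R$ and an interval $I$.

\begin{theorem}\label{inv}
Suppose that, for some $b$, the set $X^{+b}$ determines $X$ whenever $X$ is a box or a shell. Then $\omega$ is invertible.
\end{theorem}

The proof occupies this section. The hypothesis extends to unions of boxes at mutual distance greater than $b+\ell$. Indeed, in a product of operators on such boxes, we may replace the factors by scalars one at a time.

\subsection{Factorization along discs}

\begin{lemma}\label{ring}
Put $t=b+4\ell$ and $b'=10t$. Then $X^{+b'}$ determines $X$ for every ring $X$.
\end{lemma}

\begin{proof}
If a side of $R'$ is shorter than $10t$, then $X^{+b'}\supset(R\times I)^{+b}$ and we are done. Otherwise, write $X$ as the union of its four sides $X_1,\dots,X_4$. These are boxes that overlap in the corners $Z_i=X_i\cap X_{i+1}$, with indices mod $4$. Put $P=P_{X^{+b'}}$, and let $P'$ be the product of its factors outside $\bigcup Z_i^{+\ell}$. It suffices to show that $Pa_2a_4a_1a_3P\in\CC P$ for homogeneous $a_i\in\fA(X_i)$. Each factor of $P'$ commutes with $a_2a_4$ or with $a_1a_3$, so
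\begin{equation}\label{cut}
Pa_2a_4a_1a_3P=(Pa_2a_4P')(P'a_1a_3P).
\end{equation}

At the corner $Z_i$, apply Lemma \ref{fill} with $C=Z_i^{+(b+2\ell)}$ and $T=C^{+\ell}$. The resulting operators are supported in $Z_i^{+t}$. The set $T^{+\ell}\setminus C$ lies in a shell whose $b$-neighbourhood contains only factors of $P'$. So filling at a corner is possible on the range of $P'$.

Let $y_1$ be $a_1$ multiplied on the left by the factors of $P'$ that touch $X_1$. Vectors in the range of $y_1P$ satisfy all factors of $P$, except possibly those in $Z_4^{+\ell}\cup Z_1^{+\ell}$. Let $K_j$ run over the products of a filling operator at $Z_4$ with one at $Z_1$. Then $y_1P=\sum K_j^*K_jy_1P$, and
\[
K_jy_1P=PK_jy_1P\in\CC P,
\]
because $K_jy_1$ is supported in the box $X_1^{+t}$. Therefore $y_1P=u_1P$, where $u_1$ is homogeneous and supported in $Z_4^{+t}\cup Z_1^{+t}$.

Define $y_3$ and $u_3$ in the same way. Then
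\[
P'a_1a_3P=y_1y_3P=y_1u_3P=\pm u_3y_1P=\pm u_3u_1P.
\]
The adjoint of the first bracket in \eqref{cut} has a similar form. So \eqref{cut} equals $PuP$, with $u$ supported on the four separated boxes $Z_i^{+t}$. This is a multiple of $P$.
\end{proof}

\subsection{Assembling the state from cells}
We now prepare $\omega$ by four layers of local quantum channels. Layered preparations of this general kind appear in \cite{BK}.

\begin{proof}[Proof of Theorem \ref{inv}]
Put $t_3=10(b'+\ell)$, $t_{k-1}=10t_k$ and $N=10t_0$. Let $S_k$ be the $t_k$-neighbourhood of the $k$-skeleton of the grid of mesh $N$, so that $S_3=\RR^3$. Starting from a product state, we produce states that satisfy $S_0,S_1,S_2,S_3$ in turn.

For $S_0$, fill with $T$ the cube of radius $t_0$ around a vertex and $C=T^{+\ell}$. There is no condition to check.

Suppose that $k\ge1$ and that $S_{k-1}$ is satisfied. Put $u=t_{k-1}/2$. For the cell $c=[0,N]^k\times\{0\}$, set
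\begin{align*}
C_c&=[u,N-u]^k\times[-t_k-\ell,t_k+\ell]^{3-k},\\
T_c&=[u-\ell,N-u+\ell]^k\times[-t_k,t_k]^{3-k},
\end{align*}
and similarly for the other $k$-cells. Then $T_c$ consists of the terms in $S_k$ that touch $C_c$, and the boxes $T_c^{+\ell}$ are pairwise disjoint. The set $T_c^{+\ell}\setminus C_c$ is contained in
\[
\big([u-2\ell,N-u+2\ell]^k\setminus(u,N-u)^k\big)\times[-t_k-\ell,t_k+\ell]^{3-k}.
\]
For $k=1,2,3$, this is a pair of separated boxes, a ring, or a shell. Its $b'$-neighbourhood lies in $S_{k-1}$ and determines it. So we may fill all the $k$-cells simultaneously. The terms of $S_k$ that are in no $T_c$ lie in $S_{k-1}$ and touch no $C_c$, so the new state satisfies $S_k$.

Each filling is an application of the channel with Kraus operators $k_i$ and $1-\pi$. It is realized by an even unitary on $T_c^{+\ell}$ and a fresh ancilla of bounded dimension. We have thus found a circuit of depth four that takes a product state to a state whose restriction to the original system is $\omega$. As $\omega$ is pure, that state has the form $\omega\otimes\chi$.
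\end{proof}

\section{The gauge theory}

We return to a topological model. A \emph{cube} now means a cube of the grid of mesh $L$, and a \emph{link} $e=(v,w)$ is a pair of adjacent cubes, also regarded as the box $v\cup w$. A \emph{wall term} is a term outside the cores of all cubes.

\subsection{The condensate}
Add an ancilla $M_v=\bigoplus_\rho K_\rho$ at the centre of each cube $v$, and let $R_v$ be the action of $G$ on it. This gives a $(G,z)$-system. By Corollary \ref{local}, $V(v^\circ)$ contains a copy of each $\overline{K_\rho}$. We choose such copies, using $\CC\Omega$ for the vacuum. Then
\[
\ell^2(G)\cong\bigoplus_\rho\overline{K_\rho}\otimes K_\rho\ \subset\ V(v^\circ)\otimes M_v .
\]
This subspace is even. In its standard basis,
\[
U(h)|g\rangle=|hg\rangle,\qquad R_v(h)|g\rangle=|gh^{-1}\rangle .
\]
The vector $\sum_g|g\rangle$ is a multiple of $\Omega\otimes\iota_v$, where $\iota_v\in M_v$ is an invariant unit vector.

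For a box $B$ of mesh $L$, let $S_B$ be the union of the cores of its cubes, and let $M_B=\bigotimes_{v\subset B}M_v$. We use $J$ to identify
\[
V(S_B)\otimes M_B=\bigotimes_{v\subset B}\big(V(v^\circ)\otimes M_v\big).
\]
An operator that commutes with $U(G)$ is a sum $x=\sum x_i\otimes y_i$, where the $x_i$ are $G$-invariant and the $y_i$ act on ancillas. So it has a local implementer $\hat x=\sum\hat x_i\otimes y_i$, as in Main Theorem \ref{main}.

Lemma \ref{move}(c) and Proposition \ref{finite} are unaffected by tensoring with $\End(M_B)$. They have the following consequence, for any $S\subset B^\circ$.
\begin{equation}\label{complete}
\parbox{.82\textwidth}{A state that satisfies the terms $P_x$ in $B^{+L}\setminus S$ agrees on $B^{-2m}$, ancillas included, with a mixture of vectors in $V(S)\otimes M_B$. The only terms needed outside $B$ are those within distance $2m$ of it, and these are wall terms.}
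\end{equation}

For a link $e$, let $q_e=\sum_g|g,g\rangle\langle g,g|$, acting on the factors of its two cubes. It is even and commutes with $U(G)$. Let $Q_e$ be the product of $\hat q_e$ with all the wall terms in $e^{+2L}$. We regard $Q_e$ as lying at the centre of $e$, so that it has range at most $4L$. The wall terms and the $Q_e$ are the \emph{condensate terms}.

\begin{lemma}
The condensate terms are commuting projections, and they have a common even ground state $\nu$.
\end{lemma}

\begin{proof}
Each $\hat q_e$ commutes with the wall terms, and with $\hat q_f$ if $e$ and $f$ have no cube in common. Suppose that they share a cube, and put $B=e^{+L}$. The operators
\[
\hat q_e-\hat q_e^*,\qquad\hat q_e^2-\hat q_e,\qquad[\hat q_e,\hat q_f]
\]
vanish on $V(S_B)\otimes M_B$. By \eqref{complete}, they vanish on every vector that satisfies the wall terms in $B^{+L}$. This proves the first claim.

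The even vectors
\[
\Phi^B_g=|g\rangle\otimes\dots\otimes|g\rangle\in V(S_B)\otimes M_B
\]
satisfy all wall terms, and $Q_e$ for $e\subset B$. Let $\nu$ be a limit point of the corresponding states as $B$ grows.
\end{proof}

\subsection{The condensate has no excitations}

\begin{proposition}\label{cond}
The condensate terms satisfy the hypothesis of Theorem \ref{inv}, with $b=20L$. The state $\nu$ is their only common ground state, and it is $G$-invariant.
\end{proposition}

\begin{proof}
\emph{Boxes.} Let $a$ be supported in a box $B_0$ of mesh $L$, and put $B=B_0^{+L}$ and $\Phi_g=\Phi_g^B$. We claim that
\begin{equation}\label{diag}
\langle\Phi_g,a\Phi_h\rangle=\delta_{gh}\langle\Phi_1,a\Phi_1\rangle .
\end{equation}
Both sides vanish for odd $a$, so let $a$ be even. Choose an admissible ordering of the cubes of $B$ that begins with a cube $v$ in the top layer. The support of $a$ is at distance more than $\ell$ from $\Lambda(v)_9$. So $a$ commutes with the fields $c(\xi)$ of $v$, and preserves the vectors that satisfy $\Lambda(v)_9$. By \eqref{inner}, the compression of $a$ to $V(S_B)\otimes M_B$ acts as the identity on the factor $V(v^\circ)\otimes M_v$. This gives \eqref{diag} for $g\ne h$. For $g=h$, use $\Phi_g=U(g)\Phi_1$ and the fact that $a$ commutes with $U(g)$.

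Let $\varphi$ satisfy the condensate terms in $B^{+L}$. By \eqref{complete}, it agrees on $B^{-2m}$ with a mixture of vectors in $V(S_B)\otimes M_B$. These are fixed by $q_e$ for all $e\subset B$, so they lie in the span of the $\Phi_g$. By \eqref{diag}, $\varphi(a)=\langle\Phi_1,a\Phi_1\rangle$.

Thus $B_0^{+2L}$ determines $B_0$, the ground state $\nu$ is unique, and the right side of \eqref{diag} is $\delta_{gh}\nu(a)$. The state $\nu$ is $G$-invariant, because $\bigotimes_vR_v(h)$ maps $\Phi_1$ to $\Phi_{h^{-1}}$. As in \eqref{cluster}, we also obtain
\begin{equation}\label{cluster2}
\nu(ya)=\nu(y)\nu(a)\quad\text{for $y$ supported in $B_0$ and $a$ outside $B_0^{+6L}$.}
\end{equation}

\emph{Shells.} Let $Z$ and $B_0$ be boxes of mesh $L$ with $Z^{+10L}\subset B_0$, and again put $B=B_0^{+L}$. Let $a$ be homogeneous and supported in $B_0\setminus Z^{+10L}$. Let $\varphi$ satisfy the condensate terms in $B^{+L}\setminus Z^\circ$. We show that $\varphi(a)=\nu(a)$.

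By \eqref{complete}, we may replace $\varphi$ by a unit vector $\eta\in V(Z^\circ\cup S_B)\otimes M_B$ that is fixed by $\hat q_e$ for all links between cubes of $B$ outside $Z$. Apply Main Theorem \ref{main} to the family formed by $Z$ and those cubes. Since those cubes are connected by links,
\[
\eta=\sum_g\kappa_g\otimes|g\rangle\otimes\dots\otimes|g\rangle,\qquad\kappa_g\in V(Z^\circ)\otimes M_Z .
\]
By compatibility with grouping, $\Phi_g=\Phi_g^Z\otimes|g\rangle\otimes\dots\otimes|g\rangle$.

Choose a cube $v$ adjacent to $Z$. On the factors of $Z$ and $v$, define
\[
x_g=\sum_{h\in G}U(h)\,|\kappa_g\rangle\langle\Phi_g^Z|\,U(h)^*\otimes|hg\rangle\langle hg| .
\]
This operator commutes with $U(G)$, so it has an implementer $\hat x_g$ supported in $Z^{+L}$. By construction, $\eta=\sum_g\hat x_g\Phi_g$. In other words, any charge in $Z$ can be drawn locally from the condensate. If $a$ is even, it commutes with the $\hat x_g$, and \eqref{diag} and \eqref{cluster2} give
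\[
\langle\eta,a\eta\rangle=\sum_g\nu(\hat x_g^*\hat x_g\,a)=\nu(a)\sum_g\nu(\hat x_g^*\hat x_g)=\nu(a).
\]
If $a$ is odd, moving it past $\hat x_g$ changes the sign of the odd part of $\hat x_g$. The result is still a multiple of $\nu(a)=0$.

\emph{Arbitrary boxes and shells.} Every box lies in a box of mesh $L$ that exceeds it by at most $L$, so the claim for boxes holds with $b=3L$. Let $X$ be a shell, with inner box $Z'$, and let $B_0$ be the smallest box of mesh $L$ that contains $X$. If a side of $Z'$ is shorter than $30L$, then $X^{+20L}\supset B_0^{+2L}$. Otherwise, choose $Z$ of mesh $L$ with $Z^{+10L}\subset\operatorname{int}Z'$ and $Z'\subset Z^{+12L}$. Then $X^{+20L}\supset B_0^{+2L}\setminus Z^\circ$, and the previous step applies.
\end{proof}

\subsection{Gauging}
It remains to see that gauging undoes the condensation. This is the passage to unitary gauge in a Higgs phase \cite{FS}.

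\begin{proposition}\label{gauge}
The state $\nu^G$ exists and is equivalent to $\omega$.
\end{proposition}

\begin{proof}
Let $B$ be a box of mesh $L$, and put $B'=B^{+2L}$. On $B^{+L}$, the state $\nu$ is given by the vector $\Phi_1^{B'}$. Tensor this vector with link variables equal to $1$, and apply $\Pi_B$. Up to normalization, the result is
\[
\Psi=\sum_{(g_v)}\ \bigotimes_{v\subset B'}|g_v\rangle\otimes\bigotimes_{(v,w)\subset B'}|g_v^{-1}g_w\rangle,
\]
where $g_v$ is arbitrary for $v\subset B$ and equals $1$ otherwise.

For a link $e=(v,w)$, consider the unitary
\[
|g_v,g_w,y\rangle\longmapsto|g_v,g_w,g_w^{-1}g_vy\rangle
\]
on the factors of $v$ and $w$ and the link variable, extended by the identity on the orthogonal complement of these vectors. It is even and commutes with $U(G)$, so it equals $\exp(ih_e)$ for a self-adjoint $h_e$ with the same properties. Choose a self-adjoint implementer $\hat h_e$, by taking a real part, and put $D_e=\exp(i\hat h_e)$.

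Colour the links with six colours so that links of the same colour share no cube. The gates $D_e$ then form a circuit $D$ of depth six, which does not depend on $B$. For a fixed local operator $a$ and large $B$, only gates inside $B$ contribute to $D^*aD$. The gates inside $B'$ send $\Psi$ to a multiple of
\[
\bigotimes_{v\subset B}(\Omega\otimes\iota_v)\ \otimes\bigotimes_{v\subset B',\,v\not\subset B}|1\rangle\ \otimes\bigotimes_{e\subset B'}|1\rangle .
\]
Factors $\Omega$ can be omitted from $J$, so this vector satisfies all the original terms $P_x$ in $B$. It therefore induces $\omega$ on $\fA(B^{-2\ell})$. The ancillas and link variables in $B$ are in a pure product state. Hence the limit that defines $\nu^G(D^*aD)$ exists, and
\[
\nu^G(D^*aD)=\Big(\omega\otimes\bigotimes_v\iota_v\otimes\delta\Big)(a).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem 1]
The particles were identified with $\Rep(G,z)$ in Section 2.a. By Proposition \ref{cond}, the state $\nu$ is $G$-invariant and is the unique common ground state of the condensate terms. It is invertible by Theorem \ref{inv}, and its gauging is equivalent to $\omega$ by Proposition \ref{gauge}. If the vacuum is the only particle, then $G$ is trivial and $\nu^G=\nu$, which gives the preliminary version.
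\end{proof}

\end{document}
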